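\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\Cv}{\mathbb{C}_v}
\newcommand{\Khat}{\hat{K}}
\newcommand{\hhat}{\hat{h}}
\newcommand{\Dbar}{\overline{D}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calD}{\mathcal{D}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\rad}{rad}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\title[Small points and ramification]
{Small points of polynomials and ramification over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 37P30. Secondary: 11G50, 11R58, 37P35}
\keywords{canonical height, filled Julia set, root discriminant}

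\begin{document}

\begin{abstract}
Benedetto proved that a non-isotrivial polynomial $\phi$ over a function
field $K$ has finitely many points of canonical height zero in each finite
extension of $K$. We replace the degree of the extension by its root
discriminant. In any characteristic, if $\phi$ has a positive Lyapunov
exponent at some place, then finiteness and a height gap hold over every
algebraic extension of bounded root discriminant. The reason is a
logarithmic lower bound for the ramification of small points. In
characteristic zero or greater than $d=\deg\phi$, the hypothesis always
holds and the bound is optimal up to a factor of two. In that case we also
show that $\phi$ has at most $CD^{2+\varepsilon}$ preperiodic points of
degree at most $D$, where $C$ depends only on $d$, $\varepsilon$, and the
genus of $K$.
\end{abstract}

\maketitle

Let $K$ be a function field in one variable, of genus $g$, over an
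algebraically closed field $\FF$ of characteristic $p\geq0$, and let
$\Khat$ be an algebraic closure of $K$. (For the finiteness questions
below, other constant fields are handled by passing to their algebraic
closures.) Let $\phi\in K[z]$ have degree $d\geq2$, and let $\hhat$ be its
canonical height \cite{CS}.

Benedetto \cite{Ben05} proved that if $\phi$ is not isotrivial, then each
finite extension of $K$ contains only finitely many points with
$\hhat(x)=0$, so that all such points are preperiodic. Baker \cite{Bak09}
extended this to rational functions and to points of sufficiently small
height. See \cite{CH,GV} for higher dimensions, and \cite{Yap} for bounds in
terms of the bad places. Uniform bounds for preperiodic points were obtained
by Doyle and Poonen \cite{DP} for $z^d+t$, and by Looper \cite{Loo} for
polynomials in characteristic zero, assuming a generalization of the $abc$
conjecture.

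Here we ask what happens in infinite extensions. For $x\in\Khat$, put
$$\gamma(x)=\frac{2g_{K(x)}-2}{[K(x):K]},$$
where $g_L$ denotes the genus of $L$. If $x$ is separable, then
$\gamma(x)-(2g-2)$ is the degree of the discriminant of $K(x)/K$ divided by
$[K(x):K]$, that is, the logarithmic root discriminant. We say that an
algebraic extension of $K$ has {\em bounded root discriminant} if $\gamma$
is bounded on it. Examples are the maximal tamely ramified extension that is
unramified outside a given finite set of places, and its perfect closure.

The closest earlier work is that of Ji and Xie \cite{JX}. For a
non-isotrivial one-parameter family of complex rational maps, other than a
flexible Latt\`es family, they show that the gonality and the ratio of genus
to degree tend to infinity along sequences of small points. For polynomials
we determine the order of growth of that ratio, with uniform constants. Our
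argument is algebraic and also works in positive characteristic.

Let $L_v$ be the Lyapunov exponent of $\phi$ at the place $v$, defined in
Section~\ref{sect:jul}, and put
$$\Lambda=\sum_v\max\{L_v,0\}.$$
If $p\nmid d$, then $\Lambda$ is the sum of the canonical heights of the
critical points. A non-isotrivial $\phi$ has $\Lambda>0$ whenever $p=0$ or
$p>d$. In any characteristic it has $\Lambda>0$ if $\phi'\neq0$ and some
critical point is not preperiodic, or if $\phi'\in K\setminus\FF$, as for
the Carlitz module. If $p>0$, let $q$ be the largest power of $p$ such that
$\phi$ is conjugate over $K$ to a polynomial in $K^q[z]$. If $p=0$, let
$q=1$.

\begin{thmA}
Suppose that $\Lambda>0$, and let $\varepsilon>0$. There is a constant $C$,
depending on $K$, $\phi$, and $\varepsilon$, with the following property.
For $\Gamma\geq0$, put $N=Cd^{(2+\varepsilon)q\Gamma/\Lambda}$. Then
$$\#\{x\in\Khat:\gamma(x)\leq\Gamma,\ \hhat(x)\leq1/N\}<N.$$
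In particular, an algebraic extension of $K$ of bounded root discriminant
contains only finitely many preperiodic points, and $\hhat$ is bounded below
by a positive constant on its other points.
\end{thmA}

The hypothesis $\Lambda>0$ cannot be weakened to non-isotriviality; see
Remark~\ref{rem:wild}. Our second theorem counts the preperiodic points in
all extensions of bounded degree at once.

\begin{thmB}
Suppose that $p=0$ or $p>d$, and that $\phi$ is not isotrivial.
\begin{enumerate}
\item[a.] For $\varepsilon>0$ and $D\geq1$, at most $CD^{2+\varepsilon}$
preperiodic points of $\phi$ have $D$ or fewer conjugates over $K$. Here $C$
depends only on $d$, $g$, and $\varepsilon$.
\item[b.] Suppose that $q=1$. If $x$ is preperiodic and has exactly $D$
conjugates, then as $D\to\infty$,
$$\big(\tfrac12-o(1)\big)\Lambda\log_dD\leq\gamma(x)\leq\Lambda\log_dD+O(1).$$
\end{enumerate}
\end{thmB}

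Both theorems rest on one inequality. Write $\phi=a_dz^d+\cdots+a_0$ and
$$H_v=\log\max\{1,|a_0|_v,\ldots,|a_d|_v,|a_d|_v^{-1}\},\qquad H=\sum_vH_v.$$
Call a subset of $\Khat$ {\em stable} if it is invariant under
$\Aut(\Khat/K)$.

\begin{thmC}
For $d\geq2$ and $\varepsilon>0$ there is a number $N_0=N_0(d,\varepsilon)$
with the following property. Suppose that $\Lambda>0$, $q=1$, and
$N\geq N_0$. Let $X\subseteq\Khat$ be a finite stable set of at least $N$
points, each of canonical height at most $H/N$. Then
$$\frac1{\#X}\sum_{x\in X}\gamma(x)\geq
\Big(\frac\Lambda2-\varepsilon H\Big)\log_dN.$$
\end{thmC}

The best one could hope for is $\Lambda$ in place of $\Lambda/2$, and hence
$1+\varepsilon$ in place of $2+\varepsilon$ in Theorems~A and~B; see
Remark~\ref{rem:sharp}. We do not reach that constant.

The idea of the proof is as follows. At a place where $L_v>0$, most small
points $x$ lie in tiny disks, on which $dx$ is prescribed to high precision.
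This lets us construct a symmetric differential that vanishes on every small
point of low genus. Such points therefore satisfy a common differential
equation, and the dynamics shows that there are few of them. The use of
symmetric differentials to bound curves of low genus goes back to Bogomolov
\cite{Bog}; see Vojta \cite{Voj} and Kim \cite{Kim} for height inequalities
obtained by differentiating algebraic points. We also use products of
iterates as a polynomial basis, as in \cite{Ben07,Bak06}, and the energy
method for equidistribution from \cite{BR,FRL}.

Section~\ref{sect:nota} fixes notation. Section~\ref{sect:jul} studies the
disks that cover the filled Julia set, and Section~\ref{sect:heights} shows
that small points are evenly distributed among them. The differential
equation is treated in Section~\ref{sect:lem}, and the theorems are proved
in Section~\ref{sect:pfs}.

\section{Background on Function Fields and Differentials}
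\label{sect:nota}

Throughout, $c$ denotes a positive constant that depends only on $d$ and may
change from line to line.

\subsection{Places}
For each place $v$ of $K$, put $|\cdot|_v=e^{-\ord_v}$. Let $\Cv$ be the
completion of an algebraic closure of $K_v$, and fix an embedding
$\Khat\subseteq\Cv$. The numbers $H_v$ are integers, so
$S=\{v:H_v>0\}$ has at most $H$ elements.

Let $L=K(x)$. A place $w\mid v$ of $L$, with ramification index $e_w$, gives
an embedding of $L$ in $\Cv$ up to conjugacy over $K_v$. Averaging a
conjugation-invariant quantity over the places $w\mid v$, with weights
$e_w/[L:K]$, is the same as averaging it over the distinct conjugates
of $x$.

\subsection{Differentials}
Let $\Omega_L$ be the space of differentials of $L$ over $\FF$. A nonzero
$\xi\in\Omega_L^{\otimes m}$ satisfies $\sum_w\ord_w\xi=m(2g_L-2)$. If
$\tau$ is a uniformizer at $w\mid v$, put
$\|\xi\|_w=|\xi/(d\tau/\tau)^m|_v$. Then
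\begin{equation}
\label{eq:norm}
\ord_w\xi=-m-e_w\log\|\xi\|_w,\qquad\text{and}\qquad
\|dy\|_w\leq|y|_v\quad\text{for }y\in L.
\end{equation}
If $x$ is inseparable over $K$, then $\Omega_K$ maps to zero in
$\Omega_{K(x)}$, and $dx\neq0$. For a derivation $\partial$ of $K$ and
$f\in K(z)$, we write $f^\partial$ for the derivative of $f$ with $z$ held
fixed.

\section{Filled Julia Sets and Lyapunov Exponents}
\label{sect:jul}

\subsection{Disks and their masses}
Fix a place $v$. Put
$$\lambda_v(z)=\lim_{n\to\infty}d^{-n}\log\max\{|\phi^n(z)|_v,1\},
\qquad\rho_v=|a_d|_v^{-1/(d-1)}.$$
The filled Julia set is $\{\lambda_v=0\}$. We recall Lemmas~4.1 and~4.2 of
\cite{Ben05}. The smallest disk $U_0$ containing this set is closed, and its
radius is $\rho_ve^{\delta_v}$ for some $\delta_v\geq0$. If $\delta_v=0$,
then $U_0$ is the filled Julia set. If $\delta_v>0$, then $\phi^{-1}(U_0)$
is a disjoint union of at least two disks in $U_0$, each mapping onto $U_0$.

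For $|z|_v>e^{2H_v}$ we have $|\phi(z)|_v=|a_d|_v|z|_v^d>|z|_v$. Hence
\begin{equation}
\label{eq:crude}
U_0\subseteq\Dbar(0,e^{2H_v}),\qquad\delta_v\leq3H_v,\qquad
\log|z|_v\leq\lambda_v(z)+2H_v .
\end{equation}

A {\em normal coordinate} is an affine coordinate over $\Cv$ in which $\phi$
is monic and $U_0=\Dbar(0,R)$, where $R=e^{\delta_v}$. In such a coordinate
the roots of $\phi$ lie in $U_0$. Thus $\phi$ is $R^{d-1}$-Lipschitz on
$U_0$, it maps $U_0$ onto $\Dbar(0,R^d)$, and $\lambda_v(z)=\log|z|_v$
outside $U_0$.

Suppose that $\delta_v>0$, and let $s>0$. In a normal coordinate,
$$\{\lambda_v\leq s\}=\phi^{-n}\big(\Dbar(0,e^{d^ns})\big)
\qquad\text{whenever }d^ns\geq\delta_v .$$
Let $\calV_s$ be the finite set of maximal disks in this set. The {\em mass}
of $V\in\calV_s$ is $\mu(V)=d^{-n}\deg(\phi^n|_V)$, which does not depend on
$n$. The masses in $\calV_s$ sum to $1$, are additive under refinement, and
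are invariant under $\phi$. Taking $n$ minimal gives
\begin{equation}
\label{eq:mass}
\mu(V)\geq s/(d\delta_v)\qquad\text{for }s\leq\delta_v .
\end{equation}
Let $r(s)$ be the logarithm of the radius of the disk of $\calV_s$
containing a given point. The Newton polygon of $\phi^n$ shows that $r$ is
continuous and piecewise linear, with slope $1/\mu(V)$. Moreover $r(s)=s$
for $s\geq\delta_v$.

The disks {\em of level $k$} are those of $\phi^{-k}(U_0)$, which correspond
to $s=d^{-k}\delta_v$. On a disk of level one, $\phi$ has degree at most
$d-1$. So a disk $V$ of level $k$ satisfies
\begin{equation}
\label{eq:level}
\mu(V)\leq(1-1/d)^k,\qquad\rad V\geq R^{-(d-1)k}\rad U_0,
\end{equation}
the second inequality coming from the Lipschitz bound.

\begin{remark}
\label{rem:q}
Over an extension of degree at most $d(d-1)$, we can conjugate $\phi$ to a
monic polynomial fixing $0$. Then $e^{\delta_v}$ is the maximum of $1$ and
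the absolute values of its roots. Thus $\phi$ is isotrivial if every
$\delta_v$ vanishes, and a nonzero $\delta_v$ is at least $d^{-3}$. Passing
from $K$ to $K^q$ divides $\delta_v$ by $q$, so $q$ is finite when $\phi$ is
not isotrivial.
\end{remark}

\subsection{Lyapunov exponents}
Define a homomorphism $M_v:\Cv(z)^\times\to\mathbb R$ by
$$M_v(a)=\log|a|_v\quad(a\in\Cv^\times),\qquad
M_v(z-\alpha)=\lambda_v(\alpha)+\log\rho_v .$$
It is compatible with changes of coordinate. Factoring $\phi(z)-\alpha$
shows that
\begin{equation}
\label{eq:inv}
M_v(f\circ\phi)=M_v(f).
\end{equation}
The {\em Lyapunov exponent} is $L_v=M_v(\phi')$, or $-\infty$ if $\phi'=0$.
If $\phi'\neq0$, the product formula gives $\sum_vL_v=\sum\hhat(\alpha)$,
where $\alpha$ runs over the critical points with multiplicity. If
$p\nmid d$, then $L_v=\sum\lambda_v(\alpha)$.

For a nonzero polynomial $f$ and any $k\geq0$ we have
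\begin{equation}
\label{eq:mean}
M_v(f)\leq\sum_{V\text{ of level }k}\mu(V)\log\sup_V|f|_v .
\end{equation}
It suffices to check this for $f=z-\alpha$ in a normal coordinate. Choose
$y\in U_0$ with $|\phi^k(\alpha)-y|_v=\max\{|\phi^k(\alpha)|_v,R\}$. This
number is at least $e^{d^k\lambda_v(\alpha)}$, and \eqref{eq:mean} follows
by factoring $\phi^k(z)-y$. The case $k=0$, which is also valid when
$\delta_v=0$, gives
\begin{equation}
\label{eq:Lup}
L_v\leq(d-1)\delta_v\leq3dH_v .
\end{equation}

\begin{lemma}
\label{lem:lln}
Suppose that $\delta_v>0$ and $\phi'\neq0$. Let $\varepsilon>0$, $n\geq2$,
and $k=\lceil2d\log n\rceil$. Call a disk of level $n+k$ {\em good} if
$$\log|(\phi^n)'|_v\geq n(L_v-\varepsilon H_v)$$
everywhere on it. The good disks have total mass at least $1-\eta_n$, where
$\eta_n$ depends only on $d,\varepsilon,n$ and tends to $0$ as $n\to\infty$.
\end{lemma}

\begin{proof}
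Choose a disk $V$ of level $n+k$ at random according to mass. For
$0\leq j<n$, let $V_j$ be the disk of level $k$ containing $\phi^j(V)$. Each
$V_j$ is distributed according to mass. Moreover $V_i$ and $V_j$ are
independent if $j\geq i+k$, because $\phi^k$ maps each disk of level $k$
onto $U_0$ with constant degree.

Put $u(V_j)=\log\sup_{V_j}|\phi'|_v$. Its mean is at least $L_v$ by
\eqref{eq:mean}. By \eqref{eq:level}, its values lie in an interval of
length $d^2k\delta_v\leq3d^2kH_v$. Chebyshev's inequality now shows that
$\sum_ju(V_j)\geq n(L_v-\varepsilon H_v)$, except with probability at most
$18d^4k^3/(\varepsilon^2n)$.

The probability that some $V_j$ contains a critical point is at most
$nd(1-1/d)^k\leq d/n$. Otherwise $|\phi'|_v$ is constant on each $V_j$, and
$\log|(\phi^n)'|_v=\sum_ju(V_j)$ on $V$.
\end{proof}

\begin{lemma}
\label{lem:tame}
Suppose that $p=0$ or $p>d$, and that $\delta_v>0$. Put $b(s)=\#\calV_s$.
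Then $L_v\geq\delta_v$, and for $D\geq1$,
$$\int_{\delta_v/D}^\infty(b(s)-1)\,ds\leq L_v(1+\log_dD).$$
\end{lemma}

\begin{proof}
A disk on which $\phi$ has degree $e$ contains exactly $e-1$ critical
points, since $e\neq0$ in $\FF$. Summing over $\calV_s$ gives
$$b(s)-1=d\,(b(ds)-1)+\#\{\alpha:\phi'(\alpha)=0,\ \lambda_v(\alpha)>s\}.$$
We have $b(s)=1$ for $s\geq\delta_v$, and $b(s)\geq2$ for $s<\delta_v$ by
the minimality of $U_0$. Thus the largest $\lambda_v(\alpha)$ equals
$\delta_v$, and $L_v\geq\delta_v$. Iterating the recursion, we find that the
integral equals
$$\sum_\alpha\sum_{j\geq0}\max\{\lambda_v(\alpha)-d^j\delta_v/D,\ 0\}.$$
For each $\alpha$, at most $1+\log_dD$ terms are nonzero.
\end{proof}

By Remark~\ref{rem:q}, it follows that $\Lambda>0$ for every non-isotrivial
$\phi$ when $p=0$ or $p>d$.

\section{Canonical Heights and Equidistribution}
\label{sect:heights}

For a finite stable set $X$ we have
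\begin{equation}
\label{eq:global}
\sum_v\sum_{x\in X}\lambda_v(x)=\sum_{x\in X}\hhat(x),\qquad
\sum_v\sum_{x\neq y}\log\frac{\rho_v}{|x-y|_v}=0 .
\end{equation}
The first identity is the local decomposition of $\hhat$, and the second is
the product formula. Sums over $x\neq y$ run over ordered pairs in $X$.

\begin{lemma}
\label{lem:energy}
Suppose that $\delta_v>0$. Let $X\subseteq\Cv$ have $P$ elements, let
$s_1>0$, and write $n_V=\#(X\cap V)$. Let $W_v\geq0$ be the sum of
$\log(\rad V/|x-y|_v)$ over the pairs $x\neq y$ lying in a common disk
$V\in\calV_{s_1}$. Then
$$\sum_{x\neq y}\log\frac{\rho_v}{|x-y|_v}\geq
W_v-P^2s_1+\int_{s_1}^\infty I(s)\,ds,$$
where
$$I(s)=\sum_{V\in\calV_s}\frac{n_V(n_V-1)}{\mu(V)}-P(P-1).$$
\end{lemma}

\begin{proof}
Use a normal coordinate. Given $x\neq y$, let $s_0$ be the infimum of those
$s\geq s_1$ for which $x$ and $y$ share a disk of $\calV_s$. Let $r(s)$ be
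the logarithm of the radius of the disk containing $x$. The pair contributes
$$-(s_0-s_1)+\int_{s_0}^\infty(r'(s)-1)\,ds=s_1-r(s_0)$$
to the integral. Also $r(s_0)-\log|x-y|_v\geq0$, and this difference is the
corresponding term of $W_v$ if the points share a disk of $\calV_{s_1}$. Now
sum over all pairs.
\end{proof}

\begin{lemma}
\label{lem:equi}
Let $N\geq3$, and let $X$ be a finite stable set of at least $N$ points,
each of canonical height at most $H/N$. Let $a\geq0$ be an integer with
$d^{a+1}\leq N$. There are numbers $\tau_v\geq0$, for the places with
$\delta_v>0$, such that
$$\sum_v\delta_v\tau_v^2\leq cd^aH\,\frac{\log N}N,$$
and such that for every union $E$ of disks of level $a$ at $v$, the
proportion of $X$ lying in $E$ is at least $\mu(E)-\tau_v$.
\end{lemma}

\begin{proof}
Let $P=\#X$. If $\delta_v>0$, put
$\chi_v(s)^2=\sum_{V\in\calV_s}(n_V/P-\mu(V))^2/\mu(V)$. Then
\begin{equation}
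\label{eq:I}
I(s)=P^2\chi_v(s)^2-2P\,\#\{x\in X:\lambda_v(x)>s\}
-\Big(\sum_{V\in\calV_s}\frac{n_V}{\mu(V)}-P\Big).
\end{equation}
The last bracket is at most $0$ for $s\geq\delta_v$, and otherwise at most
$Pd\delta_v/s$ by \eqref{eq:mass}. Apply Lemma~\ref{lem:energy} with
$s_1=\delta_v/N$. Where $\delta_v=0$, use instead the inequality
$\log(\rho_v/|x-y|_v)\geq-\lambda_v(x)-\lambda_v(y)$. Summing over $v$ and
using \eqref{eq:global}, we obtain
$$\sum_{\delta_v>0}\int_{\delta_v/N}^\infty\chi_v(s)^2\,ds
\leq\frac{2H}N+\sum_v\delta_v\Big(\frac1N+\frac{d\log N}P\Big)
\leq cH\frac{\log N}N .$$
Let $\tau_v$ be the infimum of $\chi_v$ on
$[d^{-a-1}\delta_v,d^{-a}\delta_v]$. The first assertion follows. For $s$ in
this interval, $\calV_s$ refines the set of disks of level $a$, and
$\sum_V|n_V/P-\mu(V)|\leq\chi_v(s)$ by Cauchy--Schwarz. This gives the
second assertion.
\end{proof}

\section{Three Lemmas}
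\label{sect:lem}

In this section we assume that $\Lambda>0$, so that $H\geq1$. Fix
$0<\varepsilon<1$, and let $n$ be large in terms of $d$ and $\varepsilon$.
Put
$$m=\lceil1/\varepsilon\rceil,\qquad\ell=n+\lceil2d\log n\rceil,\qquad
M=\lceil3d^2n/\varepsilon\rceil,\qquad\Delta=Md^{\ell+2}.$$
Let $T=\{v:L_v>\varepsilon H_v\}$. By \eqref{eq:Lup}, we have $T\subseteq S$,
and $\delta_v\geq\varepsilon H_v/d$ for $v\in T$. Put
$\theta_v=n(L_v-\varepsilon H_v)$ for $v\in T$, and $\theta_v=0$ otherwise.
Then
$$\theta_v\leq3dnH_v,\qquad
\Theta:=\sum_v\theta_v\geq n(\Lambda-\varepsilon H).$$

For $v\in T$, let $E_v$ be the union of those disks of level $\ell+1$ that
lie in the good disks of Lemma~\ref{lem:lln}. This set is invariant under
conjugation over $K_v$. For $y\in\Khat$, let $\beta_v(y)$ be the proportion
of the conjugates of $y$ lying outside $E_v$. Finally, fix a uniformizer
$\pi_v\in K$ at each $v\in S$.

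\begin{lemma}
\label{lem:slope}
For each $v\in S$ there is a polynomial $\sigma_v\in K_v[z]$ of degree less
than $\Delta$ such that $\omega_v=dz-\sigma_v(z)\,d\pi_v/\pi_v$ has the
following property. For every finite extension $L/K$, every place $w\mid v$
of $L$, and every $y\in L$,
$$\log\|\omega_v(y)\|_w\leq\Delta\lambda_v(y)+
\begin{cases}
2H_v-\theta_v&\text{if }v\notin T\text{ or }y\in E_v,\\
3dnH_v&\text{otherwise.}
\end{cases}$$
\end{lemma}

\begin{proof}
If $v\notin T$, take $\sigma_v=0$ and use \eqref{eq:norm} and
\eqref{eq:crude}. Suppose that $v\in T$. Put $\partial=\pi_v\,d/d\pi_v$ and
$f=-(\phi^n)^\partial/(\phi^n)'$. If $y$ lies in a good disk, then
$\phi^n(y)\in U_0$, and so
\begin{equation}
\label{eq:leaf}
\Big\|dy-f(y)\frac{d\pi_v}{\pi_v}\Big\|_w
=\frac{\|d(\phi^n(y))\|_w}{|(\phi^n)'(y)|_v}\leq e^{2H_v-\theta_v}.
\end{equation}
On $U_0$, both $|\phi'|_v$ and $|\phi^\partial|_v$ are at most
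$e^{(2d+1)H_v}$. By the chain rule, $|f|_v\leq B:=e^{3dnH_v}$ on every good
disk. It remains to approximate $f$ by a polynomial.

Let $Q=(\phi^{\ell+2}-\phi^{\ell+1})^M$, which has degree $\Delta$. Every
disk of level $\ell$ maps onto $U_0$ under $\phi^\ell$, so $|Q|_v$ has the
same supremum $Q_0$ on all of them. In a normal coordinate, $\phi(z)-z$ is
monic with its roots in $U_0$, and $Q_0=R^{d^2M}$. It follows that
\begin{equation}
\label{eq:Q}
\begin{aligned}
|Q(y)|_v/Q_0&\leq e^{\Delta\lambda_v(y)}&&\text{for all }y,\\
|Q(y)|_v/Q_0&\leq e^{-2M\delta_v}\leq B^{-2}&&\text{for }y\in E_v .
\end{aligned}
\end{equation}

For a good disk $V$, let $P_V$ be the sum of the principal parts of $f/Q$ at
its poles in $V$. Weierstrass division on $V$, by the factor of $Q$ whose
roots lie in $V$, gives $|f/Q-P_V|_v\leq B/Q_0$ on $V$ and
$|P_V|_v\leq B/Q_0$ outside $V$. Put $\sigma_v=Q\sum_VP_V$, the sum being
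over the good disks. Then
$$|\sigma_v-f|_v\leq B|Q|_v/Q_0\ \text{ on the good disks},\qquad
|\sigma_v|_v\leq B|Q|_v/Q_0\ \text{ elsewhere}.$$
Since $B^{-1}\leq e^{-\theta_v}$, the required bounds follow from
\eqref{eq:leaf} and \eqref{eq:Q}.

To see that $\sigma_v\in K_v[z]$, write $Q=Q_1Q_2$ in $K_v[z]$, where $Q_1$
accounts for all the roots in good disks. Then $\sigma_v$ is the unique
polynomial of degree less than $\Delta$ that is congruent to $f$ modulo
$Q_1$ and to $0$ modulo $Q_2$.
\end{proof}

\begin{lemma}
\label{lem:form}
There is a nonzero form $F=\sum_{i=0}^mF_i(z)(dz)^i$, where
$F_i\in K[z]\otimes\Omega_K^{\otimes(m-i)}$ has degree less than
$2m^2\Delta$, with the following property. Let $x\in\Khat$ and $y\in K(x)$.
Suppose either that $F(y)\neq0$ in $\Omega_{K(x)}^{\otimes m}$, or that
$y=x$ is inseparable over $K$. Then
\begin{equation}
\label{eq:point}
\gamma(x)\geq\frac\Theta2-c\Big(\varepsilon nH+H+m\Delta\hhat(y)
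+n\sum_{v\in T}H_v\beta_v(y)\Big).
\end{equation}
\end{lemma}

\begin{proof}
For an integer $j\geq0$ with base $d$ expansion $\sum j_ad^a$, put
$u_j=\prod_a(\phi^a)^{j_a}$. This polynomial has degree $j$. If
$j<2m^2\Delta$, then $j$ has at most $2n$ digits, because $n$ is large. By
\eqref{eq:crude}, at every place
\begin{equation}
\label{eq:basis}
\log|u_j(y)|_v\leq j\lambda_v(y)+4dnH_v .
\end{equation}

Consider the $K$-vector space of forms with $\deg F_i<(m^2+m-i)\Delta$. The
products $u_j(dz)^i$ identify it with the generic fiber of the vector bundle
$\bigoplus_{i,j}\Omega^{\otimes(m-i)}$ on the curve of $K$. The average of
$i$ over the index pairs $(i,j)$ is
$$\frac m2-\frac{m+2}{12m+6},$$
which lies between $m/2-1$ and $m/2$. As $m\geq2$, Riemann--Roch shows that
the Euler characteristic of this bundle, divided by its rank, is at least
$-2m$. (It is nonnegative if $g\geq1$.)

We now modify the bundle at each $v\in S$. Put
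$$b_v=\lfloor(m/2-1)\theta_v\rfloor-(2m+2)H_v,$$
and take as the new local lattice the set of forms
$$\sum_{i,j}t_{ij}\,u_j\,\omega_v^i\,(d\pi_v/\pi_v)^{m-i},\qquad
t_{ij}\in K_v,\quad\ord_vt_{ij}\geq b_v-\lfloor i\theta_v\rfloor .$$
Replacing $d\pi_v$ by $d\pi_v/\pi_v$ only increases the degree of the
bundle. Replacing $dz$ by $\omega_v$ preserves our space, since
$\deg\sigma_v<\Delta$. This substitution is unipotent, so it does not change
the degree. Hence the modification at $v$ raises the slope by at least
$$(m/2-1)\theta_v-1-b_v\geq(2m+1)H_v .$$
The new bundle therefore has positive Euler characteristic. Let $F$ be a
nonzero global section.

Suppose that $F(y)\neq0$, and let $w\mid v$ be a place of $K(x)$. If
$v\notin S$, then $F(y)$ can have a pole only where $y$ does, and
$\ord_wF(y)\geq-3m^2\Delta e_w\lambda_v(y)$. If $v\in S$, then
Lemma~\ref{lem:slope} and \eqref{eq:basis} give
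$$\log\|F(y)\|_w\leq-b_v+(4dn+2m)H_v+3m^2\Delta\lambda_v(y),$$
except that $6dmnH_v$ must be added when $v\in T$ and $y\notin E_v$. Sum
$\ord_wF(y)$ over all $w$ using \eqref{eq:norm}, and divide by $[K(x):K]$.
The result is
\begin{align*}
m\gamma(x)\geq{}&\sum_{v\in S}\big(b_v-m-(4dn+2m)H_v\big)\\
&-3m^2\Delta\hhat(y)-6dmn\sum_{v\in T}H_v\beta_v(y).
\end{align*}
This implies \eqref{eq:point}, since $1/m\leq\varepsilon$ and
$\Theta\leq3dnH$.

If $y=x$ is inseparable, then $\omega_v(x)=dx\neq0$ for every $v\in S$.
Summing the orders of $dx$ in the same way gives
$$\gamma(x)\geq\Theta-3H-\Delta\hhat(x)-6dn\sum_{v\in T}H_v\beta_v(x),$$
which again implies \eqref{eq:point}.
\end{proof}

\begin{lemma}
\label{lem:zero}
Suppose that $q=1$. At most $6m^3d^m\Delta$ separable points $x\in\Khat$
satisfy $F(\phi^j(x))=0$ for all $0\leq j\leq m$.
\end{lemma}

\begin{proof}
Choose $t\in K$ with $dt\neq0$, and put $\partial=d/dt$. Write
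$F=G(z,dz/dt)(dt)^m$ with $G\in K[z,w]$, and define
$$\Phi(z,w)=\big(\phi(z),\ \phi'(z)w+\phi^\partial(z)\big).$$
For each $x$ in question, $(x,\partial x)$ is a common zero of the
polynomials $G_j=G\circ\Phi^j$ with $0\leq j\leq m$. These have degree at
most $m$ in $w$ and at most $3m^2d^m\Delta$ in $z$. The bound is clear if
$G$ does not involve $w$. If the $G_j$ have no common factor in $K(z)[w]$,
the bound follows by taking the resultant in $w$ of $G_0$ and a general
$K$-linear combination of the others.

Suppose, then, that they have a common factor. Call an irreducible plane
curve over $\Khat$ {\em horizontal} if it dominates the $z$-line. Some
horizontal curve and its first $m$ images under $\Phi$ lie in $\{G=0\}$,
which has at most $m$ horizontal components. So some horizontal curve is
periodic under $\Phi$. Let $Z$ be the union of its images and their
conjugates over $K$. We will derive a contradiction from the following fact:
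\begin{equation}
\label{eq:nocob}
f\in\Khat(z),\quad a\geq1,\quad f\circ\phi=(\phi')^af
\qquad\Longrightarrow\qquad f=0 .
\end{equation}
Indeed, if $f\neq0$, then \eqref{eq:inv} gives $aL_v=0$ for all $v$, whereas
$\Lambda>0$.

{\em Step 1: $Z$ is the graph of some $W\in K(z)$.}
Let $w_1,\ldots,w_r$ be the distinct points of $Z$ over a general $z$. Since
$\phi'\neq0$, the map $\Phi$ sends them bijectively to the points over
$\phi(z)$. If $r\geq2$, a power of $\prod_{i\neq j}(w_i-w_j)$ is a rational
function of $z$ contradicting \eqref{eq:nocob}. So $r=1$, and $Z$ is given
by $w^e=W(z)$, where $W\in K(z)$ and $e$ is $1$ or a power of $p$. Take $e$
minimal. Invariance of $Z$ means that
\begin{equation}
\label{eq:W}
W\circ\phi=(\phi')^eW+(\phi^\partial)^e .
\end{equation}
Suppose that $e>1$. Differentiating in $z$ gives
$W'\circ\phi=(\phi')^{e-1}W'$, so $W'=0$. Applying $\partial$ then gives
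$W^\partial\circ\phi=(\phi')^eW^\partial$, so $W^\partial=0$. Thus $W$ is a
$p$-th power in $K(z)$, contrary to minimality. Hence $e=1$.

{\em Step 2: $W=\alpha z+\beta$ with $\alpha,\beta\in K$.}
By \eqref{eq:W}, every preimage of a finite pole of $W$ is a pole. But every
finite point has an infinite backward orbit, since at a place with
$\delta_v>0$ that orbit meets every disk of every level. So $W$ is a
polynomial. Comparing degrees in \eqref{eq:W} gives $\deg W\leq1$.

{\em Step 3: conclusion.}
Equation \eqref{eq:W} says that the derivation $\calD=\partial+W\partial_z$
of $K[z]$ commutes with the substitution $z\mapsto\phi(z)$. If $p=0$, we may
extend $K$ and change coordinates so that $a_d=1$ and $a_{d-1}=0$. The
coefficients of $z^d$ and $z^{d-1}$ in \eqref{eq:W} then give
$\alpha=\beta=0$. Hence $\phi^\partial=0$, and $\phi$ is isotrivial. This
contradicts $\Lambda>0$.

If $p>0$, then $\partial^p=0$, so $\calD^p=f\partial_z$ for some $f\in K[z]$.
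This derivation also commutes with the substitution, so
$f\circ\phi=\phi'f$, and $f=0$. Thus $\calD$ is a connection on $K+Kz$ with
zero $p$-curvature. By Cartier's theorem \cite[Theorem~5.1]{Katz}, such a
connection has a basis of horizontal vectors. So there is an affine
coordinate $\zeta$ over $K$ with $\calD\zeta=0$. Write
$\zeta\circ\phi=\psi(\zeta)$. Applying $\calD$ gives $\psi^\partial=0$, so
$\psi$ has coefficients in $K^p$. This contradicts $q=1$.
\end{proof}

\section{Proofs}
\label{sect:pfs}

\begin{proof}[Proof of Theorem C]
We may assume that $\varepsilon<1$. Apply Section~\ref{sect:lem} with
$n=\lfloor(1-\varepsilon)\log_dN\rfloor$. For large $N$ we have
$\Delta\leq N^{1-\varepsilon/2}$. Below, $o(1)$ denotes a quantity that
tends to zero as $N\to\infty$, at a rate depending only on $d$ and
$\varepsilon$.

For $v\in T$, put $E_v^*=\bigcap_{j=0}^m\phi^{-j}(E_v)$. By
Lemma~\ref{lem:lln}, this is a union of disks of level $a=\ell+m+1$, of
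total mass at least $1-(m+1)\eta_n$. Let $\beta_v^*(x)$ be the proportion of
the conjugates of $x$ lying outside $E_v^*$. Since
$\delta_v\geq\varepsilon H_v/d$ on $T$, Lemma~\ref{lem:equi} and
Cauchy--Schwarz give $\sum_{v\in T}H_v\tau_v=o(1)H$. Therefore
\begin{equation}
\label{eq:avg}
\frac1{\#X}\sum_{x\in X}\sum_{v\in T}H_v\beta_v^*(x)
\leq\sum_{v\in T}H_v\big((m+1)\eta_n+\tau_v\big)=o(1)H .
\end{equation}

Let $x\in X$ be any point other than those counted in Lemma~\ref{lem:zero}.
Then Lemma~\ref{lem:form} applies with $y=\phi^j(x)$ for some
$0\leq j\leq m$. We have $\beta_v(y)\leq\beta_v^*(x)$ and
$m\Delta\hhat(y)\leq m\Delta d^mH/N=o(1)H$. Hence
$$\gamma(x)\geq\frac{n\Lambda}2-(c\varepsilon+o(1))nH
-cn\sum_{v\in T}H_v\beta_v^*(x).$$
The remaining points form a proportion $o(1)$ of $X$, and they satisfy
$\gamma(x)\geq-2$. Average over $X$, using \eqref{eq:avg} and
$\Lambda\leq3dH$. This gives
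$$\frac1{\#X}\sum_{x\in X}\gamma(x)\geq
\Big(\frac\Lambda2-(c\varepsilon+o(1))H\Big)\log_dN .$$
Rescaling $\varepsilon$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem A]
Suppose first that $q=1$. Choose $\varepsilon'>0$ with
$\Lambda/2-\varepsilon'H\geq\Lambda/(2+\varepsilon)$, and take
$C>\max\{1,N_0(d,\varepsilon')\}$. The set in the theorem is stable. If it
had at least $N$ points, it would contain a finite stable set $X$ with at
least $N$ points. Since $H\geq1$, Theorem~C would show that the average of
$\gamma$ on $X$ exceeds $\Gamma$, which is absurd.

In general, conjugate $\phi$ into $K^q[z]$ and work over $K^q$. This divides
$\Lambda$ and $\hhat$ by $q$. The fields $K^q(x)$ and $K(x)$ have the same
genus, and $[K^q(x):K^q]\geq[K(x):K]$. So the condition
$\gamma(x)\leq\Gamma$ is preserved, and the first case applies.

For the last assertion, suppose that $\gamma\leq\Gamma$ on $L$. Then $L$
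contains fewer than $N$ preperiodic points. If $x\in L$ is not preperiodic,
one of the distinct points $\phi^j(x)$ with $0\leq j\leq N$ has height
greater than $1/N$. Thus $\hhat(x)>d^{-N}/N$.
\end{proof}

Theorem~B also needs an upper bound for $\gamma$.

\begin{prop}
\label{prop:upper}
Suppose that $p=0$ or $p>d$. If $x$ is preperiodic and has exactly $D$
conjugates over $K$, then $\gamma(x)\leq\Lambda\log_dD+cH+2g$.
\end{prop}

\begin{proof}
Let $X$ be the set of conjugates of $x$. If $\delta_v>0$, apply
Lemma~\ref{lem:energy} with $s_1=\delta_v/D$. Since $\lambda_v$ vanishes on
$X$, we have $I(s)=0$ for $s\geq\delta_v$. For $s<\delta_v$, put
$t_V=n_V-D\mu(V)$. By \eqref{eq:I}, \eqref{eq:mass}, and the inequality
$t^2-t\geq-1/4$,
$$I(s)=\sum_{V\in\calV_s}\frac{t_V^2-t_V}{\mu(V)}-D(b(s)-1)
\geq-\Big(\frac{d\delta_v}{2s}\Big)^2-D(b(s)-1).$$
If $\delta_v=0$, define $W_v$ using the single disk $U_0$, so that
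$W_v=\sum_{y\neq y'}\log(\rho_v/|y-y'|_v)$. Then \eqref{eq:global} and
Lemma~\ref{lem:tame} give
\begin{equation}
\label{eq:Wsum}
\sum_vW_v\leq D(\Lambda\log_dD+cH).
\end{equation}

Let $e$ be the inseparable degree of $x$. The field $L=K(x^e)$ is separable
of degree $D$ over $K$, and it has the same genus as $K(x)$. We bound its
different at the embedding given by $y\in X$. Let $V$ be the disk containing
$y$ that is used in $W_v$.

The mean of the fixed points of $\phi$ lies in $K\cap U_0$, and $V$ contains
an iterated preimage $y_0$ of it. This preimage is obtained by successive
extensions of degree at most $d$, so it is tamely ramified over $K_v$.
Choose a finite tame extension $K'/K_v$ containing $y_0$ and an element
$\pi$ with $|\pi|_v\geq\rad V$. We can make $|\pi|_v$ arbitrarily close to
$\rad V$. For $v\notin S$, take instead $K'=K_v$, $y_0=0$, and $\pi=1$.

The element $((y-y_0)/\pi)^e$ is integral and generates $K'(y^e)$ over $K'$.
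The different of this extension divides the derivative of its minimal
polynomial at that element. All conjugates of $y$ over $K'$ lie in $V$, and
the different of $K'/K_v$ has valuation less than $1$. Hence the different
of $K_v(y^e)/K_v$ has valuation at most
$$1+e\sum_{y'\in X\cap V,\ y'\neq y}\log\frac{\rad V}{|y-y'|_v},$$
where the term $1$ may be omitted if $v\notin S$. By Riemann--Hurwitz,
$$2g_L-2\leq D(2g-2+\#S)+e\sum_vW_v .$$
Divide by $[K(x):K]=eD$ and apply \eqref{eq:Wsum}.
\end{proof}

\begin{proof}[Proof of Theorem B]
Part~b follows from Proposition~\ref{prop:upper} and from Theorem~C, applied
to the conjugates of $x$ with $N=D$.

For part~a, conjugate $\phi$ over $K(a_d^{1/(d-1)})$ to
$\psi=z^d+b_{d-2}z^{d-2}+\cdots+b_0$. Each $b_i^{d-1}$ lies in $K$. So
$K_1=K(b_0,\ldots,b_{d-2})$ is a tame extension of degree less than $d$,
ramified only at zeros and poles of the nonzero $b_i$. If $p=0$, put
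$K_2=K_1$. Otherwise let $K_2$ be the smallest of the fields $K_1^{p^j}$
that contains all the $b_i$. A point with at most $D$ conjugates over $K$
corresponds to a point with at most $dD$ conjugates over $K_2$.

From now on, $q$, $H$, $\Lambda$, and $\gamma$ refer to $\psi$ over $K_2$. We
have $q=1$. Indeed, the normal form $\psi$ is unique up to a $(d-1)$-th root
of unity, and its coefficients are separable over any field of definition.
The nonzero $b_i$ have at most $2dH$ distinct zeros and poles in all. Hence
the common genus $g'$ of $K_1$ and $K_2$ satisfies $g'\leq c(g+H)$.

At each place, $0$ is the mean of the preimages of any point of $U_0$, so
$0\in U_0$. The coordinate is therefore normal, and
$H_v\leq d\delta_v\leq dL_v$ by Lemma~\ref{lem:tame}. Thus
$1\leq H\leq d\Lambda$.

By Proposition~\ref{prop:upper}, the points to be counted satisfy
$\gamma\leq\Gamma$, where
$$\Gamma/\Lambda=\log_dD+c(g+1).$$
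Since $H\leq d\Lambda$, the numbers $\varepsilon'$ and $C$ in the proof of
Theorem~A can be chosen to depend only on $d$ and $\varepsilon$. That
theorem now bounds the number of points by
$Cd^{(2+\varepsilon)c(g+1)}D^{2+\varepsilon}$.
\end{proof}

\begin{remark}
\label{rem:sharp}
Under the hypotheses of Theorem~B, choose a preperiodic point that is not in
the forward orbit of a critical point. Its $d^n$ preimages under $\phi^n$
are preperiodic of degree $O(d^n)$. By Proposition~\ref{prop:upper}, they
satisfy $\gamma\leq\Lambda n+O(1)$. So the coefficient $1/2$ in Theorem~C
cannot be replaced by a number greater than $1$. Likewise, the $2$ in the
exponents of Theorems~A and~B cannot be replaced by a number less than $1$.
\end{remark}

\begin{remark}
Under the same hypotheses, $\phi^n(z)-z$ has $O(d^{(1/2+\varepsilon)n})$
distinct irreducible factors over $K$. Indeed, Theorem~B.a, applied in
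dyadic ranges, bounds the number of factors with at most $d^{n/2}$ distinct
roots. There are at most $d^{n/2}$ others.
\end{remark}

\begin{remark}
\label{rem:wild}
Let $p>0$, $K=\FF(t)$, and $\phi=z+tz^p+z^{p^2}$. Then $\phi$ is not
isotrivial, but $\phi'=1$, so $\Lambda=0$. The roots of the iterates of
$\phi$ are infinitely many preperiodic points, all unramified away from
$t=\infty$. Over a finite extension of $K_\infty$, Drinfeld's uniformization
\cite[\S7]{Dr} presents $\phi$ as the quotient of $\psi=z+z^p$ by a lattice
with one generator $y$. The roots then lie in the field generated by the
iterated preimages of $y$ under $\psi$. That field is a compositum of
extensions $z^p-z=ay$ with $a\in\FF$, whose conductors are bounded. By the
conductor-discriminant formula, the roots generate an extension of $K$ of
bounded root discriminant. So the conclusion of Theorem~A fails for $\phi$.
\end{remark}

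\end{document}
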